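\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bigO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Uniqueness of pole-free solutions and the number of real poles for the first Painlev\'e hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $m$-th member of the Painlev\'e I hierarchy has exactly one real pole-free solution if $m$ is even, and none if $m$ is odd. This holds for all real values of the times, with no condition at infinity. For $m=2$ it is the uniqueness conjectured by Dubrovin. For every other real solution, the number of poles in $[-r,r]$ has the exact order $r^{(2m+3)/(2m+2)}$. We also characterize by their Stokes multipliers the real solutions with finitely many poles on a half-line.
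\end{abstract}

\section{Introduction and statement of results}

Set $\LL_{-1}=4$, and let $\LL_0,\LL_1,\ldots$ be the differential polynomials in $q(s)$ without constant term that satisfy
\begin{equation}\label{Lenard}
\frac{d}{ds}\LL_{k+1}=\left(\frac14\frac{d^3}{ds^3}-2q\frac{d}{ds}-q_s\right)\LL_k .
\end{equation}
Thus $\LL_0=-4q$ and $\LL_1=6q^2-q_{ss}$. For $m\geq1$, the $P_{\rm I}^m$ equation is the equation of order $2m$
\begin{equation}\label{PIm}
s+\LL_m(q)+\sum_{j=1}^{m-1}t_j\LL_{j-1}(q)=0,\qquad t_1,\ldots,t_{m-1}\in\R .
\end{equation}
Its local solutions extend to meromorphic functions on $\C$ \cite{Sh1}. We call a solution \emph{real} if it is real on $\R$, and \emph{pole-free} if it has no poles on $\R$.

Real pole-free solutions were first discussed in the context of matrix models \cite{BMP,Moore}. Dubrovin \cite{Dub} conjectured that $P_{\rm I}^2$ has one and only one such solution for each $t_1$, and that it describes Hamiltonian PDEs near a gradient catastrophe. Existence was shown by Claeys and Vanlessen \cite{CV}. Claeys \cite[Theorem 1.1]{Cl} then proved that for every even $m$ and all real $t_j$, equation (\ref{PIm}) has a real pole-free solution. We denote his solution by $q_*$. He did not expect an analogue for odd $m>1$. For $m=1$ it is classical that there is none \cite{Bou}.

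Less is known about uniqueness. For $m=2$ and $t_1=0$, it was studied by Moore \cite{Moore} under an asymptotic condition, and Grava, Kapaev and Klein \cite{GKK} credit Kapaev \cite{Kap95} with a proof of uniqueness in this case. For general $m$, the solution is specified through its Riemann--Hilbert problem and its asymptotics, see \cite{Cl} and recently \cite{DDL}. We know of no earlier result that covers all real solutions for $m>2$, or for $m=2$ and $t_1\ne0$. Our first theorem does so.

\begin{theorem}\label{thm1}
Let $m\geq1$ and $t_1,\ldots,t_{m-1}\in\R$. Let $q$ be a real solution of (\ref{PIm}), and let $N(r)$ be the number of its distinct poles in $[-r,r]$. Then exactly one of the following holds:
\begin{itemize}
\item[(i)] $m$ is even and $q=q_*$,
\item[(ii)] there are constants $c,C>0$, depending on $q$, such that for all large $r$
\begin{equation}\label{count}
c\,r^{\frac{2m+3}{2m+2}}\leq N(r)\leq C\,r^{\frac{2m+3}{2m+2}}.
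\end{equation}
\end{itemize}
In particular, $P_{\rm I}^m$ has exactly one real pole-free solution if $m$ is even, and none if $m$ is odd.
\end{theorem}

\begin{remark}
The uniqueness holds for each fixed choice of the times. Neither the KdV flows nor any growth condition is assumed. In particular, the profile that appears in the small dispersion limit of KdV at a critical point of any order \cite[Section 1.1]{Cl} is determined by the ODE and by being real and smooth.
\end{remark}

\begin{remark}
A lower estimate for the number of poles in large complex disks is due to Shimomura \cite{Sh2}. It does not locate poles on the real line. We do not determine the best constants in (\ref{count}).
\end{remark}

\subsection{Poles on a half-line}

Each solution of (\ref{PIm}) has Stokes multipliers $\sigma_k$, $k\in\mathbb Z$, defined in (\ref{Stokes}) below. If the solution is real, then $\sigma_{-k}=-\overline{\sigma_k}$, so $i\sigma_0$ is real. Consider the conditions
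\begin{align*}
&(S_+):&&\text{$m$ is even, and $\sigma_k=0$ for all odd $k$ with $1\leq k\leq m$;}\\
&(S_-):&&\text{$i\sigma_0\geq0$, and $\sigma_k=0$ for all even $k$ with $1\leq k\leq m$.}
\end{align*}
We identify a sign $\e=\pm$ with the number $\pm1$.

\begin{theorem}\label{thm2}
Let $q$ be a real solution of (\ref{PIm}) and let $\e=\pm$.
\begin{itemize}
\item[(i)] If $(S_\e)$ holds, then $q$ has finitely many poles on the half-line $\e s\geq0$.
\item[(ii)] If $(S_\e)$ fails, there is a constant $C$ such that, whenever $\e s$ is large enough, $q$ has a real pole within distance $C|s|^{-\frac1{2m+2}}$ of $s$.
\end{itemize}
\end{theorem}

For odd $m$, every real solution therefore has infinitely many positive poles.

\begin{remark}
For $m=1$, Theorem \ref{thm2} agrees with Kapaev's classification of real Painlev\'e I transcendents \cite{Kap88}, see also \cite{LX}. Families of solutions without poles far out on a half-line were constructed in \cite{DZ}, and for $m=2$ in \cite{GKK}, where they are described by vanishing Stokes multipliers. These results overlap with part (i). Part (ii) is the one that gives uniqueness.
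\end{remark}

\subsubsection*{Outline}
Section \ref{sec2} recalls the Lax pair. In Section \ref{sec3} we re-scale it along a sequence of points and study the growth of its solutions by means of subharmonic functions. These functions describe a harmonic map to a tree in the sense of \cite{GS}. The link between such maps and WKB problems is the subject of \cite{KNPS}, and the conditions they impose on the spectral curve are the Boutroux conditions familiar from isomonodromy theory \cite{Kap02}. We prove directly what we need.

In Section \ref{sec4} we combine this with a re-scaling argument of Zalcman type \cite{Zal} and with Weyl theory. This gives Theorem \ref{thm2}(ii) and the uniqueness. In Section \ref{sec5} we count real poles by a winding number, in the spirit of Levinson's theorem. The idea that real poles contribute to an index goes back to Grinevich and Novikov \cite{GN}, who treat finite-gap potentials.

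Throughout, $q$ is a fixed real solution, $n=2m+3$, and $\C_+$ is the open upper half-plane. A point $s$ is \emph{regular} if it is not a pole of $q$.

\section{Lax pair and Stokes multipliers}\label{sec2}

\subsection{Lax pair}
We use the normalization of \cite[Section 2.2]{Cl}. Let
\[
\beta=\frac12\sum_{j=0}^{m}\LL_{m-1-j}\zeta^j+\frac12\sum_{k=1}^{m-1}t_k\sum_{j=0}^{k-1}\LL_{k-2-j}\zeta^j=2\zeta^m-2q\zeta^{m-1}+\cdots,
\]
and put $\alpha=-\frac12\beta_s$ and $\gamma=(\zeta+2q)\beta-\frac12\beta_{ss}$. By (\ref{Lenard}) and (\ref{PIm}), the system
\begin{equation}\label{Lax}
\Psi_s=L\Psi,\quad \Psi_\zeta=A\Psi,\qquad L=\begin{pmatrix}0&1\\ \zeta+2q&0\end{pmatrix},\quad A=\begin{pmatrix}\alpha&\beta\\ \gamma&-\alpha\end{pmatrix}
\end{equation}
is compatible: $A_s-[L,A]=L_\zeta$. We identify a solution $\Psi=(\psi,\psi_s)^T$ with its first component. Define
\[
R=-\det A=\tfrac14\beta_s^2-\tfrac12\beta\beta_{ss}+(\zeta+2q)\beta^2,\qquad
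\theta=\frac4n\zeta^{n/2}+\sum_{j=1}^{m-1}\frac{4t_j}{2j+1}\zeta^{j+1/2}+s\zeta^{1/2}.
\]
The formal series $y=\frac14\sum_{k\geq0}\LL_{k-1}\zeta^{-k}$ satisfies
\begin{equation}\label{GD}
\tfrac14y_s^2-\tfrac12yy_{ss}+(\zeta+2q)y^2=\zeta .
\end{equation}
Indeed, by (\ref{Lenard}) the left side has zero $s$-derivative for every function $q$, and it equals $\zeta$ for $q=0$. Equation (\ref{PIm}) gives $\beta=\zeta^{-1/2}\theta_\zeta\, y+\bigO(\zeta^{-2})$. Hence
\begin{equation}\label{Rtheta}
R=\theta_\zeta^2+\bigO(\zeta^{m-1}),\qquad \sqrt R=\theta_\zeta+\bigO(\zeta^{-3/2}).
\end{equation}

\subsection{Canonical solutions}
We recall a standard fact from the theory of irregular singular points and isomonodromic deformations \cite{Was,FIKN,Moore}. For each $k\in\mathbb Z$, (\ref{Lax}) has a unique solution $\Psi_k=(\psi_k,\partial_s\psi_k)^T$ with an expansion
\begin{equation}\label{psik}
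\psi_k\sim\zeta^{-1/4}e^{-(-1)^k\theta}\bigl(1+y_1(s)\zeta^{-1/2}+y_2(s)\zeta^{-1}+\cdots\bigr),\qquad \Bigl|\arg\zeta-\frac{2\pi k}n\Bigr|<\frac{3\pi}n,
\end{equation}
as $\zeta\to\infty$. It is entire in $\zeta$, and holomorphic and single-valued on the set of regular $s\in\C$. The expansion is uniform in closed subsectors and locally uniform in $s$, so it can be differentiated in $s$.

The Wronskian $W(f,g)=fg_s-f_sg$ of two solutions of (\ref{Lax}) is independent of $s$ and $\zeta$. By (\ref{psik}), $W(\psi_k,\psi_{k\pm1})=2(-1)^k$. So there are constants $\sigma_k$, the Stokes multipliers, such that
\begin{equation}\label{Stokes}
\psi_{k+1}=\psi_{k-1}+\sigma_k\psi_k .
\end{equation}
Write $f^*(s,\zeta)=\overline{f(\bar s,\bar\zeta)}$. By uniqueness, $\psi_{k+n}=-i\psi_k$ and $\psi_k^*=\psi_{-k}$. In particular $\sigma_{-k}=-\overline{\sigma_k}$. Since $W(\psi_{-1},\psi_1)=-2\sigma_0$, we have
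\begin{equation}\label{sigma0}
\Im\bigl(\overline{\psi_1}\,\partial_s\psi_1\bigr)=i\sigma_0\qquad\text{for real $s$ and $\zeta$.}
\end{equation}
We write $j\sim k$ if $\psi_j$ and $\psi_k$ are proportional. Thus $k\not\sim k+1$, and $k-1\sim k+1$ if and only if $\sigma_k=0$.

\subsection{Re-scaling}
For regular $s\in\R$, define
\[
\mu(s)=\max\{1,|s|\}^{\frac1{2m+2}},\qquad \Lambda(s)=\max\Bigl\{\mu(s),\ \max_{0\leq j\leq2m-1}|q^{(j)}(s)|^{\frac1{j+2}}\Bigr\}.
\]
To \emph{re-scale at $s_0$} means to put $\lambda=\Lambda(s_0)$, $\hbar=\lambda^{-n}\leq1$, and
\[
Q(x)=\lambda^{-2}q(s_0+x/\lambda),\qquad \Phi_k(z)=\diag(\lambda^{1/2},\lambda^{-1/2})\Psi_k(s_0,\lambda^2z).
\]
Let $a=s_0\lambda^{-2m-2}$ and $\hat t_j=t_j\lambda^{2j-2m-2}$. By homogeneity,
\begin{equation}\label{scaled}
a+\hbar x+\LL_m(Q)+\sum_{j=1}^{m-1}\hat t_j\LL_{j-1}(Q)=0,\qquad \hbar\Phi_k'=\hat A(z)\Phi_k .
\end{equation}
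Here $\hat A$, and likewise $\hat R$ and $\hat\theta$, are obtained by replacing $\zeta,s,t_j,q^{(j)}$ with $z,a,\hat t_j,Q^{(j)}(0)$. The coefficients of $\hat A$ are bounded independently of $s_0$. By (\ref{Rtheta}), $\sqrt{\hat R}$ has a primitive $\hat g=\hat\theta+\bigO(z^{-1/2})$ for large $z$, uniformly in $s_0$.

\begin{lemma}\label{WKB}
There is a constant $\rho$ such that, uniformly for regular $s_0\in\R$, $|z|\geq\rho$ and $|\arg z-\frac{2\pi k}n|\leq\frac{2\pi}n$,
\[
\Phi_k(z)=\diag(z^{-1/4},z^{1/4})\left[\begin{pmatrix}1\\-(-1)^k\end{pmatrix}+\bigO(z^{-1})\right]e^{-(-1)^k\hat g(z)/\hbar}.
\]
\end{lemma}

\begin{proof}
Let $D=\diag(z^{-1/4},z^{1/4})$. Then $D^{-1}\hat AD=2z^{m+1/2}\bigl(\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)+\bigO(z^{-1})\bigr)$. This matrix is diagonalized by some $T=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)+\bigO(z^{-1})$, analytic in $z^{-1/2}$. With $\Phi_k=DTY$, we get
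\[
Y'=\left[\frac{\hat g'}{\hbar}\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\frac1{4z}\begin{pmatrix}0&1\\1&0\end{pmatrix}+\bigO(z^{-2})\right]Y.
\]
Let $k$ be even; for odd $k$, exchange $Y_1$ and $Y_2$. From a point $z_1$ of the sector, go to infinity along the half-line in the variable $z^{n/2}$ that has direction $e^{\pm i\pi/4}$, the sign being that of $\arg z_1-2\pi k/n$. This path stays in the sector, and $|z|\geq|z_1|/2$ on it. If $\rho$ is large, then $\Re(\hat g'dz)\geq|z|^{m+1/2}|dz|$ along it.

The ratio $v=Y_1/Y_2$ tends to $0$ at the far end, and $v'=2\hbar^{-1}\hat g'v+\bigO(z^{-1})$ as long as $|v|\leq1$. When the path is traversed from infinity to $z_1$, $|v|$ therefore decreases wherever $C|z|^{-n/2}<|v|\leq1$. Hence $v(z_1)=\bigO(z_1^{-n/2})$. It follows that $(\log Y_2+\hat g/\hbar)'=\bigO(z^{-2})$ in the sector. We integrate this from infinity, where $Y_2e^{\hat g/\hbar}\to1$ by (\ref{psik}).
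\end{proof}

\section{Limits of the re-scaled system}\label{sec3}

Let $s_\nu\in\R$ be regular points with $|s_\nu|\to\infty$, and re-scale at $s_\nu$. Then $\hbar\to0$ and $\hat t_j\to0$. Along a subsequence, $a_\nu\to a$, and the initial data of $Q_\nu$ at $0$ converge. So $Q_\nu$ converges near $0$ to a real solution $Q$ of
\begin{equation}\label{stat}
a+\LL_m(Q)=0,\qquad\text{with}\quad\max\bigl\{|a|,|Q(0)|,\ldots,|Q^{(2m-1)}(0)|\bigr\}=1 .
\end{equation}
Let $A_\infty(x,z)$ be the matrix $A$ built from $Q$ with all $t_j=0$, and let $\alpha_\infty,\beta_\infty$ be the entries of its first row. It satisfies $\partial_xA_\infty=[L_\infty,A_\infty]$, where $L_\infty$ is $L$ with $\zeta+2q$ replaced by $z+2Q$. Hence $R_\infty=-\det A_\infty$ is independent of $x$. We have $\hat A\to A_\infty(0,\cdot)$ and, for $|z|\geq\rho$, $\hat g\to g$, where
\begin{equation}\label{gas}
(g')^2=R_\infty,\qquad g(z)=\frac4nz^{n/2}+az^{1/2}+\bigO(z^{-1/2}).
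\end{equation}

\subsection{Subharmonic limits}
The functions $u_k^\nu=\hbar\log\|\Phi_k\|$ are subharmonic on $\C$, and their gradients are bounded by $\|\hat A\|$. By Lemma \ref{WKB} and the Arzel\`a--Ascoli theorem, a further subsequence converges locally uniformly to continuous subharmonic functions $u_k=u_{k+n}$, and
\begin{equation}\label{ukfar}
u_k=-(-1)^k\Re g\qquad\text{for }|z|\geq\rho,\ \Bigl|\arg z-\frac{2\pi k}n\Bigr|\leq\frac{2\pi}n .
\end{equation}
Put $U=\max_ku_k$. Then $U(\bar z)=U(z)$. If $j\sim k$, then $u_j=u_k$. If $j\not\sim k$, then $\det(\Phi_j,\Phi_k)$ is a non-zero constant, and every $\Phi_i$ is a linear combination of $\Phi_j$ and $\Phi_k$. The constant and the coefficients do not depend on $\nu$. Therefore
\begin{equation}\label{pair}
u_j+u_k\geq0,\qquad\max\{u_j,u_k\}=U\qquad\text{if }j\not\sim k .
\end{equation}
In particular, $|u_k|\leq U$ everywhere, and $U=|\Re g|$ for $|z|\geq\rho$.

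\begin{proposition}\label{tree}
Let $\Omega$ be a component of $\{U>0\}$. There is one equivalence class of indices such that, on $\Omega$, $u_k=-U$ for $k$ in this class and $u_k=U$ for all other $k$. Moreover $U$ is harmonic in $\Omega$, $\Omega$ is unbounded, and $(2\partial_zU)^2=R_\infty$ in $\Omega$.
\end{proposition}

\begin{proof}
We have $2\partial_zu_k^\nu=\langle\hat A\Phi_k,\Phi_k\rangle/\|\Phi_k\|^2$, which depends only on the line spanned by $\Phi_k$. So, locally uniformly,
\[
|\nabla(u_j^\nu-u_k^\nu)|\leq C\frac{|\det(\Phi_j,\Phi_k)|}{\|\Phi_j\|\|\Phi_k\|}\leq C'e^{-(u_j^\nu+u_k^\nu)/\hbar}.
\]
Hence $u_j-u_k$ is locally constant on $\{u_j+u_k>0\}$.

The function $H=U+\min_ku_k$ is non-negative, and it vanishes for $|z|\geq\rho$ by (\ref{ukfar}). Suppose $H(z_1)>0$, and choose $j$ with $u_j(z_1)=U(z_1)$. Then $u_j+u_k>0$ at $z_1$ for every $k$. So all differences $u_j-u_k$ are constant near $z_1$, and $H=2u_j+{\rm const}$ there. Thus $H$ is subharmonic on the bounded open set $\{H>0\}$ and zero on its boundary. It follows that $H\equiv0$.

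The relatively closed sets $\{u_k=-U\}$ therefore cover $\Omega$. By (\ref{pair}) they are disjoint for inequivalent $k$. As $\Omega$ is connected, the first claim follows from (\ref{pair}). Both $U$ and $-U$ are now subharmonic in $\Omega$, so $U$ is harmonic there. The maximum principle shows that $\Omega$ is unbounded. The last identity holds where $|z|>\rho$, and so in all of $\Omega$ by analytic continuation.
\end{proof}

We call $\{\arg z=2\pi k/n\}$ the \emph{$k$-th ray}. By (\ref{ukfar}), $u_k<0$ far out on this ray. Consequently,
\begin{equation}\label{rays}
\text{if the $j$-th and $k$-th rays end in the same component of $\{U>0\}$, then $j\sim k$.}
\end{equation}

\begin{lemma}\label{cone}
Let $z_1\in\C$ and $|\xi|=1$, and suppose that $\xi A_\infty(0,z_1)$ has real eigenvalues $\pm c$, $c>0$. Let $\Phi^\nu$ be non-zero solutions of $\hbar\Phi'=\hat A\Phi$ whose directions at $z_1$ stay away from the eigenline of $-c$. Then, for all small $y>0$,
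\[
\liminf_{\nu\to\infty}\ \hbar\log\frac{\|\Phi^\nu(z_1+\xi y)\|}{\|\Phi^\nu(z_1)\|}\geq\frac{cy}2 .
\]
The set $\{U>0\}$ is dense in $\C$.
\end{lemma}

\begin{proof}
In coordinates $X_\pm$ along the two eigenlines, $\hbar\,dX_\pm/dy=\pm cX_\pm+o(1)\|X\|$ as $y\to0$ and $\nu\to\infty$. For fixed $\delta>0$, the cone $|X_+|\geq\delta|X_-|$ is thus forward invariant for small $y$ and large $\nu$. In this cone, $\hbar\,d\log|X_+|/dy\geq c/2$. This proves the inequality.

A suitable $\xi$ exists whenever $R_\infty(z_1)\neq0$. We may write the transfer matrix from $z_1$ to $z_1+\xi y$ in terms of $(\Phi_0,\Phi_1)$, which has determinant $2$. This bounds the left side of the inequality by $U(z_1)+U(z_1+\xi y)$. So $U$ cannot vanish identically near $z_1$.
\end{proof}

\subsection{The case $a=0$}

\begin{proposition}\label{rigid}
If $a=0$, then $R_\infty=4z^{2m+1}$.
\end{proposition}

\begin{proof}
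Let $V=\frac4n|\Re z^{n/2}|$. Define $v_k=-V$ on the sectors $|\arg z-2\pi j/n|<\pi/n$ with $j\sim k$, and $v_k=V$ elsewhere. Adjacent sectors have inequivalent indices. So, near each point $z\neq0$, $v_k$ is harmonic or the modulus of a harmonic function. Being continuous at $0$, it is subharmonic on $\C$.

Let $d=\max_k|u_k-v_k|$. Consider large $z$ between the rays $j$ and $j+1$. There $u_j=-u_{j+1}=-(-1)^j\Re g$, and $u_k=|\Re g|$ if $k$ is equivalent to neither $j$ nor $j+1$. The same formulas hold for the $v_k$, with $\frac4nz^{n/2}$ in place of $g$. Since $a=0$, (\ref{gas}) shows that $d\to0$ at infinity.

Suppose $d(z_1)>0$ and $U(z_1)\geq V(z_1)$. Then $U(z_1)>0$. Take $k$ with $u_k(z_1)=-U(z_1)$. At $z_1$, we have $d=U-V$ if $v_k=-V$, and $d=U+V$ otherwise. In both cases $d(z_1)=v_k(z_1)-u_k(z_1)$. Near $z_1$, $u_k$ is harmonic, so $v_k-u_k$ is a subharmonic minorant of $d$. Hence $d$ satisfies the sub-mean value inequality at $z_1$. The case $V(z_1)\geq U(z_1)$ is symmetric. By the maximum principle $d\equiv0$. So $U=V$, and $R_\infty=(2\partial_zV)^2=4z^{2m+1}$.
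\end{proof}

\begin{lemma}\label{rational}
If $a=0$, then $Q$ is a rational function that vanishes at infinity.
\end{lemma}

\begin{proof}
A Darboux transformation at energy zero replaces $2Q=v^2+v_x$ by $2\tilde Q=v^2-v_x$. Its inverse is of the same kind. Adler and Moser \cite{AM} showed that finitely many such transformations, starting from $0$, give a potential $Q=-(\log\vartheta)_{xx}$ with $\vartheta$ a polynomial. It is thus enough to transform $Q$ into $0$ on some small disk.

By Proposition \ref{rigid}, $y=\beta_\infty/(2z^m)$ is a polynomial in $1/z$, with constant term $1$, which satisfies
\begin{equation}\label{GD2}
\tfrac14y_x^2-\tfrac12yy_{xx}+(z+2Q)y^2=z.
\end{equation}
We use induction on its degree $d$. If $d=0$, then $Q=0$. Otherwise, work on a disk where the coefficient $y_d$ of $z^{-d}$ does not vanish. By (\ref{GD2}), the functions $M_\pm=(\frac12y_x\pm z^{1/2})/y$ solve $M_x+M^2=z+2Q$. As $z\to0$, $M_\pm=v+\bigO(z)$ with $v=y_d'/(2y_d)$. Hence $v_x+v^2=2Q$.

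Let $f_\pm$ have logarithmic derivatives $M_\pm$ and product $y$. Their Wronskian is $\pm2z^{1/2}$. The functions $\tilde f_\pm=(M_\pm-v)f_\pm$ solve $\tilde f_{xx}=(z+2\tilde Q)\tilde f$, and their Wronskian is $-z$ times that of $f_\pm$. For a product of two solutions, the left side of (\ref{GD2}) is a quarter of the squared Wronskian. Therefore
\[
\tilde y=-z^{-1}y(M_+-v)(M_--v)=y-z^{-1}\bigl(\tfrac12y_{xx}-2Qy-vy_x+v^2y\bigr)
\]
satisfies (\ref{GD2}) with $\tilde Q$. The second expression shows that $\tilde y$ is a polynomial in $1/z$ with constant term $1$. The first shows that its degree is at most $d-1$.
\end{proof}

\section{Long intervals without poles}\label{sec4}

Suppose that the conclusion of Theorem \ref{thm2}(ii) is false. We will show that $(S_\e)$ holds.

\subsection{A bounded limit}
By assumption, there are points $\tilde s_\nu$ with $\e\tilde s_\nu\to+\infty$, and numbers $K_\nu\to\infty$, such that $q$ has no pole in $I_\nu=\{s\in\R:|s-\tilde s_\nu|\leq K_\nu/\mu(\tilde s_\nu)\}$. We may assume $K_\nu\leq\mu(\tilde s_\nu)$. Let $s_\nu$ maximize $\operatorname{dist}(s,\partial I_\nu)\Lambda(s)$ over $I_\nu$, and put $\lambda=\Lambda(s_\nu)$. The maximum is at least $K_\nu$. So $\Lambda(s_\nu+x/\lambda)\leq2\lambda$ for real $x$ with $|x|\leq K_\nu/2$.

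We apply Section \ref{sec3} to this sequence. The limit $Q$ exists on all of $\R$, it is bounded together with its derivatives, and $\e a\geq0$.

We use the following facts from Weyl theory \cite[Chapter 9]{Teschl}. For $z\in\C_+$, the equation $f_{xx}=(z+2Q)f$ has solutions $f_\pm$, unique up to a factor, that lie in $L^2$ near $\pm\infty$, and their derivatives then lie in $L^2$ as well. The functions $M_\pm=\partial_xf_\pm/f_\pm$ are analytic in $z\in\C_+$, and $\Im M_+<0<\Im M_-$.

Multiplication by $A_\infty$ maps solutions of $\Psi_x=L_\infty\Psi$ to solutions. It preserves square integrability, since $A_\infty$ is bounded in $x$. So $(1,M_\pm)^T$ are eigenvectors of $A_\infty$. Their eigenvalues are $\mp w$, where $w=\alpha_\infty+\beta_\infty M_-$ is analytic in $\C_+$ and $w^2=R_\infty$. We have $2w/\beta_\infty=M_--M_+\in\C_+$, which forces $w\sim2z^{m+1/2}$ at infinity. Thus $g$ extends analytically to $\C_+$, and continuously to $\R$, with $g'=w$ and
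\begin{equation}\label{Herg}
M_-=\frac{g'-\alpha_\infty}{\beta_\infty},\qquad\Im M_->0,\qquad\Im\frac{g'}{\beta_\infty}>0\qquad\text{in }\C_+ .
\end{equation}
On the real axis we always use boundary values from $\C_+$.

Suppose $a=0$. Then $g'=2z^{m+1/2}$ by Proposition \ref{rigid}. The function $-\beta_\infty/g'$ maps $\C_+$ to itself, so it is $\bigO(1/y)$ at $z=iy$ as $y\downarrow0$. This forces $\beta_\infty=2z^m$ for every $x$. Hence $Q\equiv0$, which contradicts (\ref{stat}). We conclude that $\e a>0$.

\subsection{Identification of the $g$-function}
As $R_\infty$ is real and has an analytic square root in $\C_+$, its zeros of odd order are real. Denote them by $e_0<e_1<\cdots<e_{2d}$. Then $g'=\Pi\sqrt{R_0}$, where $R_0=\prod_i(z-e_i)$ and $\Pi$ is a real polynomial.

\begin{lemma}\label{Ug}
We have $U=|\Re g|$ on $\overline{\C_+}$, and $\Re g(e_i)=0$ for all $i$.
\end{lemma}

\begin{proof}
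Let $\Omega$ be a component of $\{U>0\}$ that meets $\C_+$. Then $\Omega\cap\C_+$ is connected and unbounded. Indeed, if $\Omega$ meets $\R$ it is symmetric, and a path in $\Omega$ can be reflected into $\overline{\C_+}$ and then pushed off the axis. Since $U=|\Re g|$ for large $z$, the identity theorem gives $U=\pm\Re g$ on $\Omega\cap\C_+$. The first claim follows because $\{U>0\}$ is dense. If $U(e_i)>0$, then $2\partial_zU$ would be an analytic square root of $R_\infty$ near $e_i$, which is impossible.
\end{proof}

\begin{proposition}\label{gfun}
We have $d=0$. The point $z_0=e_0$ satisfies $az_0^{m+1}<0$, and
\begin{equation}\label{gformula}
g(z)=\frac4nz^{n/2}+(m+1)a\int_1^\infty\sqrt{uz-z_0}\;u^{-n/2-1}\,du,\qquad z\in\overline{\C_+}.
\end{equation}
\end{proposition}

\begin{proof}
Define $p$ by
\begin{equation}\label{defp}
(m+1)a\,p=\frac n2g-zg'.
\end{equation}
By (\ref{gas}), $p=z^{1/2}+\bigO(z^{-1/2})$. By Lemma \ref{Ug}, $\Re p(e_i)=0$. Differentiation gives $p'=E/\sqrt{R_0}$, where $E$ is the real polynomial defined by
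\begin{equation}\label{defE}
(m+1)a\,E=\bigl((m+\tfrac12)\Pi-z\Pi'\bigr)R_0-\tfrac12z\Pi R_0'.
\end{equation}
The behavior of $p$ at infinity shows that $E$ has degree $d$. On each of the $d$ intervals $(e_{2i},e_{2i+1})$, $p'$ is real and has integral zero. So $E$ has one zero in each of them, and no other zeros. In particular $E(e_i)\neq0$, and (\ref{defE}) gives $e_i\neq0$.

Suppose $d\geq1$. One of the intervals $[e_0,e_1]$ and $[e_1,e_2]$ does not contain $0$. The function $z^{-m-1/2}g'$ vanishes at both of its endpoints. On the other hand, (\ref{defp}) implies
\[
\bigl(z^{-m-1/2}g'\bigr)'=-(m+1)a\,z^{-m-3/2}p'.
\]
Taking real parts would be enough on $[e_0,e_1]$ if $p'$ kept its sign, but there $E$ has a zero, so we use the gap condition in a different form. By (\ref{defp}),
\begin{equation}\label{Euler}
\bigl(z^{-n/2}g\bigr)'=-(m+1)a\,z^{-n/2-1}p .
\end{equation}
On $(e_0,e_1)$, the function $\Re p$ vanishes at both endpoints and has exactly one critical point, so it has constant sign. If $0\notin[e_0,e_1]$, the real form of (\ref{Euler}) shows that $|z|^{-n/2}\Re g$ is strictly monotonic on this interval. This contradicts $\Re g(e_0)=\Re g(e_1)=0$. If $0\notin[e_1,e_2]$, we use that $E$ has no zero in $[e_1,e_2]$. Then $(z^{-m-1/2}g')'$ is non-zero and has constant argument on $(e_1,e_2)$, which contradicts $g'(e_1)=g'(e_2)=0$.

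Hence $d=0$ and $p=\sqrt{z-z_0}$. Integrating (\ref{Euler}) along a ray from infinity gives (\ref{gformula}). Finally, $g(z_0)=0$ by (\ref{defp}). Put $z=z_0$ in (\ref{gformula}) and divide by $z_0^{1/2}$. The result is that $z_0^{m+1}$ is a negative multiple of $a$.
\end{proof}

\subsection{The Stokes multipliers}
If $\e=+$, then $a>0$, so $m$ is even and $z_0<0$. For either sign, consider the rays with index $0\leq j\leq m+1$ and $(-1)^j=\e$. On them $\e z^{n/2}>0$ and $\Re\sqrt{uz-z_0}>0$. By (\ref{gformula}), $\e\Re g>0$ on these rays, so they lie in $\{U>0\}$.

\emph{The case $z_0<0$.} Here (\ref{gformula}) also gives $U(0)>0$. So these rays and their mirror images lie in a single component of $\{U>0\}$. For $\e=+$, (\ref{rays}) gives $(S_+)$. For $\e=-$, it gives $(S_-)$ with $\sigma_0=0$.

\emph{The case $z_0>0$.} Here $\e=-$. The function $g$ extends analytically to a neighborhood of $0$, and it is purely imaginary on the real axis there. By (\ref{defp}),
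\[
(m+\tfrac12)\,ig'(0)=(m+1)a/(2\sqrt{z_0})<0.
\]
So $\Re g<0$ in a small upper half-disk around $0$. This half-disk meets all of our rays. By (\ref{rays}), $\sigma_k=0$ for all even $k$ with $1\leq k\leq m$. Moreover $u_1=-U=\Re g$ in the half-disk.

It remains to find the sign of $i\sigma_0$. Take a real $z_1$ near $0$ with $\beta_\infty(0,z_1)\neq0$, and consider $M_-$ at $x=0$. By (\ref{Herg}), $M_-$ extends continuously to $z_1$ with $\Im M_-(z_1)\geq0$. The inequality is strict, because $g'(z_1)$ is imaginary and non-zero. The vector $(1,M_-(z_1))^T$ spans the eigenline of $iA_\infty(0,z_1)$ for the negative eigenvalue $ig'(z_1)$. Since $u_1(z_1+iy)<0=u_1(z_1)$ for small $y>0$, Lemma \ref{cone} with $\xi=i$ shows that the direction of $\Phi_1(z_1)$ converges to this line. By (\ref{sigma0}), $i\sigma_0>0$.

So $(S_\e)$ holds in both cases, and Theorem \ref{thm2}(ii) is proved.

\subsection{Uniqueness}

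\begin{proposition}\label{unique}
If both $(S_+)$ and $(S_-)$ hold, then $m$ is even and $q=q_*$.
\end{proposition}

\begin{proof}
The two conditions say that $m$ is even and $\sigma_1=\cdots=\sigma_m=0$. So each of $\psi_0,\ldots,\psi_{m+1}$ equals $\psi_0$ or $\psi_1$, and each of $\psi_0,\ldots,\psi_{-m-1}$ equals $\psi_0$ or $\psi_{-1}$. In particular $\psi_{m+2}=-i\psi_{-m-1}=-i\psi_{-1}$, and
\[
-2=W(\psi_{m+1},\psi_{m+2})=-iW(\psi_1,\psi_{-1})=-2i\sigma_0 .
\]
Thus $\sigma_0=-i$. Together with $\psi_{k+n}=-i\psi_k$, this expresses every $\psi_k$ in terms of $\psi_0,\psi_1$ with coefficients that do not depend on $q$.

By Theorem \ref{thm2}(ii), $q_*$ also satisfies both conditions. Let $\tilde\Psi_k$ be its canonical solutions. The matrix $(\tilde\Psi_k,\tilde\Psi_{k+1})(\Psi_k,\Psi_{k+1})^{-1}$ is then independent of $k$, and it is entire in $\zeta$. By (\ref{psik}), its first row tends to $(1,0)$ as $\zeta\to\infty$ in every direction. By Liouville's theorem, $\tilde\psi_k=\psi_k$. Since $\partial_s^2\psi_k=(\zeta+2q)\psi_k$, we get $q=q_*$.
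\end{proof}

Proposition \ref{unique} and Theorem \ref{thm2}(ii) prove all of Theorem \ref{thm1} except the upper bound in (\ref{count}).

\section{Counting real poles}\label{sec5}

\subsection{A winding number}
If $\e=+$, put $\psi=\psi_0$. If $\e=-$, assume that $i\sigma_0\geq0$ and put $\psi=\psi_1$. Let $\chi$ be the one of $\psi_{m+1},\psi_{m+2}$ whose index $k$ has $(-1)^k=\e$. In this section a prime on a function of $s$ means $\e\partial_s$, and $\arg\zeta=\pi$ for $\zeta<0$. The function $\psi$ at $+\infty$, and the function $\chi$ at $-\infty$, both satisfy
\[
f\sim\zeta^{-1/4}e^{-\e\theta},\qquad f'\sim-\zeta^{1/4}e^{-\e\theta}.
\]

For a solution $f$ of (\ref{Lax}), the number $J(f)=\Im(\bar ff')$ is the same for all real $s$ and $\zeta$. We have $J(\psi)\leq0$, because $\psi_0$ is real and by (\ref{sigma0}). Letting $\zeta\to-\infty$ gives $J(\chi)=-1$. So $\chi,\chi^*$ form a basis, and $J(\chi+b\chi^*)=|b|^2-1$. It follows that $\psi=c(\chi+b\chi^*)$ with $c\neq0$ and $|b|\leq1$. Put $f_\tau=\chi+\tau b\chi^*$, so that $J(f_\tau)\leq0$ for $0\leq\tau\leq1$.

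Let $h=\omega\zeta^{1/2}+i\eta$, where $\eta>0$, $|\omega|=1$ and $0\leq\arg\omega\leq\pi/4$. Then $\Im h\geq\eta$ for real $\zeta$. Define
\[
F(s;\zeta,\tau)=(hf_\tau-f_\tau')\,e^{\e\theta}.
\]
For regular real $s$ and real $\zeta$, $F$ does not vanish: otherwise $J(f_\tau)=|f_\tau|^2\Im h>0$. Let $\Gamma$ be the path in the $(\zeta,\tau)$-plane that runs along $(-\infty,0]\times\{0\}$, then $\{0\}\times[0,1]$, and then $[0,\infty)\times\{1\}$. Define
\[
\kappa(s)=\frac1{2\pi}\,\Delta_\Gamma\arg F(s;\cdot),
\]
where $\Delta_\Gamma$ is the increment along $\Gamma$. At the two ends of $\Gamma$, $\zeta^{-1/4}F$ tends to $1+\omega$ and to $(1+\omega)/c$, locally uniformly in $s,\omega,\eta$. So $\kappa$ is continuous in these parameters and constant modulo $1$. Hence it does not depend on $\omega$ or $\eta$, and it is constant between consecutive real poles.

\subsection{The jump at a pole}

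\begin{proposition}\label{jump}
When $s$ crosses a real pole in the direction of increasing $\e s$, $\kappa$ decreases by at least $1$.
\end{proposition}

\begin{proof}
Let $s_0$ be the pole, and put $x=\e(s-s_0)$.

\emph{Step 1: local form of $q$.} For a simple pole, the term $q^{(2m)}$ in (\ref{PIm}) would be more singular than all others. For a pole of order at least $3$, the term $q^{m+1}$ would be. So $2q=\varkappa x^{-2}+\bigO(x^{-1})$ with $\varkappa\neq0$. By (\ref{Lenard}), the coefficient of $x^{-2m-2}$ in $\LL_m$ is a non-zero multiple of $\varkappa\prod_{\ell=1}^m(\varkappa-\ell(\ell+1))$. Hence $\varkappa=\ell(\ell+1)$ for some integer $1\leq\ell\leq m$.

The solutions of $f''=(\zeta+2q)f$ are single-valued, since $\psi_0$ and $\psi_1$ are. So there is a Frobenius basis
\[
\varphi_1=x^{-\ell}(1+\bigO(x)),\qquad\varphi_2=x^{\ell+1}(1+\bigO(x)),\qquad\varphi_1\varphi_2'-\varphi_1'\varphi_2=2\ell+1,
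\]
which is continuous in $\zeta$ and real for real $x,\zeta$.

\emph{Step 2: a model polynomial.} Define $b_0=1$ and $b_{j+1}=b_j\frac{\varkappa-j(j+1)}{2(j+1)}$. The function $B(w)=e^{-w}\sum_{j=0}^\ell b_jw^{-j}$ solves $B''=(1+\varkappa w^{-2})B$. Let
\[
P(w)=w^{\ell+1}e^w\bigl(\omega B(w)-B'(w)\bigr).
\]
This is a polynomial of degree $\ell+1$ with $P(0)=\ell b_\ell\neq0$. We locate its zeros.
\begin{itemize}
\item On the imaginary axis, $\Re(\bar BB')$ is locally constant, so it equals its limit $-1$ at $\pm i\infty$. As $\Re\omega>0$, $P$ has no zeros there.
\item For $w$ in the open first quadrant, $f(u)=B(uw)$ satisfies $\Im(\bar ff_u)(1)=-\Im(w^2)\int_1^\infty|f|^2du<0$. A zero of $P$ would give $f_u(1)=\omega wf(1)$ with $\Im(\omega w)>0$. So there are no zeros there either.
\item If $\arg\omega>0$, there are no real zeros, because $B$ is real on the real axis.
\end{itemize}
For $\omega=1$, we have $\frac12P=w^{\ell+1}+\frac\varkappa2w^\ell+\frac{\varkappa^2}8w^{\ell-1}+\cdots$. The squares of the zeros thus add up to $0$, and some zero is not real. Since $P$ is real in this case, it has a zero in the open third quadrant. We fix $\arg\omega>0$ so small that this remains true, and we take $\eta=1$. Let $Z\geq1$ be the number of zeros in the third quadrant. For $x>0$, the argument principle gives
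\begin{equation}\label{windP}
\Delta_\Gamma\arg P(-x\zeta^{1/2})-\Delta_\Gamma\arg P(x\zeta^{1/2})=2\pi Z .
\end{equation}
Also, $|P(w)|$ is comparable to $(1+|w|)^{\ell+1}$ on both axes. For small real $x\ne0$, we will compare $F$ with $P$ through
\[
G_x=x^{\ell+1}F/P(x\zeta^{1/2}).
\]

\emph{Step 3: large $\zeta$.} Let $f=\psi$ for $\zeta>0$ and $f=\chi$ for $\zeta<0$, and put $y=\zeta^{1/4}e^{\e\theta}f$. The coefficients $y_j$ in (\ref{psik}) are holomorphic in a punctured disk around $x=0$. They satisfy $2y_{j+1}'=y_j''-2qy_j$, so $y_j=x^{-j}(b_j+\bigO(x))$. The function
\[
x^\ell\Bigl(y-\sum_{j=0}^\ell y_j\zeta^{-j/2}\Bigr)
\]
is holomorphic in the full disk. By (\ref{psik}) it is $\bigO(\zeta^{-(\ell+1)/2})$ on a fixed circle around $0$. By the maximum principle and Cauchy's estimate, the same bound holds for it and for its $x$-derivative in a smaller disk. With $w=x\zeta^{1/2}$, we obtain
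\[
w^{\ell+1}\bigl((1+\omega+i\zeta^{-1/2})y-\zeta^{-1/2}y'\bigr)=P(w)+\bigO\bigl((|x|+|\zeta|^{-1/2})(1+|w|)^{\ell+1}\bigr).
\]
Hence, for $|\zeta|\geq\rho_1$ and $|x|$ small,
\begin{equation}\label{tails}
G_x=c_\pm\zeta^{-(2\ell+1)/4}(1+\delta),\qquad|\delta|\leq\tfrac1{10},
\end{equation}
where $\rho_1$ is a large constant, $c_-=1$ on the negative axis, and $c_+=1/c$ on the positive axis. On each of these two tails, the increment of $\arg G_x$ is less than $\frac14$ in absolute value.

\emph{Step 4: bounded $\zeta$.} On the part of $\Gamma$ where $|\zeta|\leq\rho_1$, write $f_\tau=c_1\varphi_1+c_2\varphi_2$, with $c_1,c_2$ continuous and not both zero. Then $(2\ell+1)\Im(\bar c_1c_2)=J(f_\tau)\leq0$. So $c_1+\xi c_2\neq0$ for every $\xi\in\C_+$. Put
\[
\xi_x=\frac{h\varphi_2-\varphi_2'}{h\varphi_1-\varphi_1'},\qquad\text{so that}\quad\Im\xi_x=\frac{(2\ell+1)\Im h}{|h\varphi_1-\varphi_1'|^2}>0
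\]
for both signs of $x$. As $x\to0$, we have uniformly $\xi_x\to0$ and
\[
G_x=\bigl(\ell/P(0)+o(1)\bigr)\,e^{\e\theta(\zeta;s_0)}\,(c_1+\xi_xc_2).
\]
By (\ref{tails}), $c_1\neq0$ at $\zeta=\pm\rho_1$. Linear interpolation between $\xi_x$ and $\xi_{-x}$ stays in $\C_+$. It follows that the increments of $\arg G_x$ and $\arg G_{-x}$ on this part of $\Gamma$ differ by $o(1)$.

Altogether, $|\Delta_\Gamma\arg G_{-x}-\Delta_\Gamma\arg G_x|<\pi$ for small $x>0$. The difference $\kappa(s_0-\e x)-\kappa(s_0+\e x)$ is an integer, so by (\ref{windP}) it equals $Z\geq1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}(i)}
Assume $(S_\e)$. By Proposition \ref{jump}, it suffices to show that $\kappa$ is bounded from below. Take $\omega=\eta=1$. As $\zeta\to-\infty$, $\theta$ is imaginary and $(\chi^*)'\sim\zeta^{1/2}\chi^*$. Hence $\zeta^{-1/4}F\to2$ uniformly in $\tau$. We may therefore replace $\Gamma$ by $\R\times\{1\}$, where $F=c^{-1}(h\psi-\psi')e^{\e\theta}$. This function is analytic in $\C_+$ and continuous up to $\R$. We claim that
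\begin{equation}\label{Flimit}
\zeta^{-1/4}F\to2/c\qquad\text{as $\zeta\to\infty$ in $\overline{\C_+}$.}
\end{equation}

By $(S_\e)$, $\psi=\psi_k$ for all $0\leq k\leq m+1$ with $(-1)^k=\e$. If $m+1$ is such an index, (\ref{Flimit}) follows from (\ref{psik}). Otherwise $\e=(-1)^m$, and (\ref{psik}) gives (\ref{Flimit}) for $0\leq\arg\zeta\leq\pi-\pi/n$. In the remaining sector we write $\psi=\psi_m=\psi_{m+2}-\sigma_{m+1}\psi_{m+1}$. The first term gives the limit $2/c$, and the second contributes $\bigO(\zeta^{-1/2}e^{2\e\theta})$. For $\arg\zeta=\pi-\delta$ with $0\leq\delta\leq\pi/n$,
\[
\e\Re\theta=-\frac4n|\zeta|^{n/2}\sin\frac{n\delta}2+\bigO\bigl(\delta|\zeta|^{m-1/2}\bigr),
\]
which is at most $0$ for large $|\zeta|$. This proves (\ref{Flimit}).

By the argument principle, $\kappa(s)+\frac18$ is the number of zeros of $F$ in $\C_+$. So $\kappa\geq-\frac18$, and Theorem \ref{thm2}(i) follows.

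\subsection{The upper bound in Theorem \ref{thm1}}
We now take $\e=+$, for which $\kappa$ is defined for every real solution.

\begin{lemma}\label{kbound}
There is a constant $C$ such that $|\kappa(s)|\leq C\Lambda(s)^n$ for all regular $s\in\R$.
\end{lemma}

\begin{proof}
Re-scale at $s$, and take $\omega=1$ and $\eta=\lambda$. Let $(X_1,X_2)^T$ be the re-scaled vector that corresponds to $f_\tau$. Then $F=\lambda^{1/2}\hat Fe^{\hat\theta/\hbar}$ with $\hat F=(z^{1/2}+i)X_1-X_2$.

For $|z|\geq\rho$, Lemma \ref{WKB} shows that $F$ is a constant times $z^{1/4}(1+\bigO(z^{-1/2}))e^{(\hat\theta-\hat g)/\hbar}$ on each tail. If $\rho$ is large enough, the increment of $\arg F$ there is $\bigO(1/\hbar)$. On the segment $\zeta=0$, $F$ is affine in $\tau$, so the increment is less than $\pi$ in absolute value.

For real $z$ with $|z|\leq\rho$, $J(f_\tau)\leq0$ gives $\Im(\overline{X_1}\hat F)\geq|X_1|^2$. Hence $|X_1|\leq|\hat F|$, and then $|X_2|\leq C|\hat F|$. By (\ref{scaled}), the logarithmic $z$-derivative of $F$ is $\bigO(\hbar^{-1}|z|^{-1/2})$. So this part also contributes $\bigO(1/\hbar)=\bigO(\lambda^n)$.
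\end{proof}

\begin{lemma}\label{goodpoints}
There is a constant $C$ such that, for all large $r$, each of the intervals $[r,3r]$ and $[-3r,-r]$ contains a regular point $s$ with $\Lambda(s)\leq C\mu(s)$.
\end{lemma}

\begin{proof}
Start from a regular point within distance $1$ of $\pm2r$. If the current point is $s$, and there is a regular real $\tilde s$ with $|\tilde s-s|\leq r/(2\Lambda(s))$ and $\Lambda(\tilde s)<\Lambda(s)/2$, move to $\tilde s$. Since $\Lambda\geq1$, this process stops, and the total displacement is at most $r/2$. The final point $s_r$ lies in the required interval. With $\lambda=\Lambda(s_r)$, it satisfies
\begin{equation}\label{almostmin}
\Lambda(s_r+x/\lambda)\geq\lambda/2\qquad\text{at all regular points with }x\in[-r/2,r/2].
\end{equation}

Suppose that $\Lambda(s_r)/\mu(s_r)\to\infty$ along a sequence $r\to\infty$. Apply Section \ref{sec3} to these points. Then $a=0$, and by Lemma \ref{rational} the limit $Q$ is rational and vanishes at infinity. Fix a large real $x$ with $|Q^{(j)}(x)|^{1/(j+2)}<\frac14$ for $0\leq j\leq2m-1$. Join $0$ to $x$ by a complex path that avoids the poles of $Q$. The functions $Q_\nu$ are single-valued, so continuous dependence for (\ref{scaled}) along this path gives $Q_\nu^{(j)}(x)\to Q^{(j)}(x)$. This contradicts (\ref{almostmin}).
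\end{proof}

Let $s_-\in[-3r,-r]$ and $s_+\in[r,3r]$ be the points given by Lemma \ref{goodpoints}. By Proposition \ref{jump} and Lemma \ref{kbound},
\[
N(r)\leq\kappa(s_-)-\kappa(s_+)\leq C\bigl(\Lambda(s_-)^n+\Lambda(s_+)^n\bigr)\leq C'r^{\frac{2m+3}{2m+2}}.
\]
This completes the proof of Theorem \ref{thm1}.

\end{document}
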